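\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lin}{{\rm lin}}
\newcommand{\sect}[1]{\vskip 10pt\noindent #1.\ }
\newcommand{\stat}[2]{\vskip 5pt\noindent{\bf #1.} {\it #2}\vskip 5pt}

\begin{document}

\begin{center}
{\large\bf The Cauchy Problem for Small Dispersionless\\[4pt]
Kadomtsev--Petviashvili Waves:\\[4pt]
a Real Inverse Problem Valid up to Breaking}

\vskip 10pt
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We treat rigorously, up to the breaking time, the Cauchy problem for the dispersionless Kadomtsev--Petviashvili equation and for the Manakov--Santini system, with smooth compactly supported data of small size $\ep$. The analytic eigenfunctions of the formal theory are replaced by a real nonlinear Abel equation. Its $n$-th iterate reconstructs the unfolded wave from the scattering data with relative error $O(t^{-n})$, uniformly up to breaking. It also gives the breaking time, which is of order $\ep^{-2}$, with error $O(\ep^{2n-2})$. No analyticity, zero mass or genericity assumption is needed.
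\end{abstract}

\sect{1}
The dispersionless Kadomtsev--Petviashvili (dKP) equation
\begin{equation}\label{dkp}
u_{xt}+u_{yy}+(uu_x)_x=0
\end{equation}
is the basic integrable model of the steepening of almost one-dimensional waves. It is the reduction $v=0$ of the Manakov--Santini (MS) system
\begin{equation}\label{ms}
\begin{aligned}
&u_{xt}+u_{yy}+(uu_x)_x+v_xu_{xy}-v_yu_{xx}=0,\\
&v_{xt}+v_{yy}+uv_{xx}+v_xv_{xy}-v_yv_{xx}=0,
\end{aligned}
\end{equation}
which expresses the commutation of the vector fields
\begin{equation}\label{lax}
\begin{aligned}
&\hat L_1=\partial_y+(p+v_x)\partial_x-u_x\partial_p,\\
&\hat L_2=\partial_t+(p^2+pv_x+u-v_y)\partial_x+(u_y-pu_x)\partial_p .
\end{aligned}
\end{equation}
Manakov and Santini \cite{MS06} built a formal Inverse Scattering Transform for (\ref{dkp}) and (\ref{ms}). From it they derived a leading order longtime formula, according to which small dKP waves break near the parabola $x+y^2/4t=0$ \cite{MS08} (see also \cite{MS11}). Their scheme postulates eigenfunctions analytic in the half planes of $p$, and the solvability of the inverse problem. It has been justified for the reduction $u=0$, whose Lax pair does not contain $\partial_p$ \cite{GSW,Wu}. For dKP, analytic eigenfunctions were constructed for large $|{\rm Im}\,p|$ \cite{GS}, local well-posedness is known \cite{Roz}, and breaking was studied by formal and numerical methods \cite{GKE}. We know of no published proof of the longtime formula.

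For two-dimensional quasilinear wave equations, Alinhac \cite{Al} obtained a complete expansion of the lifespan under a nondegeneracy condition on the data (see also \cite{DWY}). For three-dimensional irrotational flows, the leading order of the lifespan was recently found without such a condition \cite{KWYY}.

In this paper we take
\begin{equation}\label{data}
u|_{t=0}=\ep u_0,\qquad v|_{t=0}=\ep v_0,\qquad u_0,v_0\in C_0^\infty(\RR^2;\RR),\quad u_0\not\equiv0,
\end{equation}
and prove the following for small $\ep>0$.

\noindent
1) {\it The solution breaks at a time}
\begin{equation}\label{m}
T=\frac1{4m^2\ep^2}+O(\ep^{-1}),\qquad
m=\max_{\xi,p}\frac1{2\pi}\int_{\RR^2}\partial_x^2u_0(\xi+\theta^2+py,y)\,d\theta\,dy>0 .
\end{equation}
{\it It has the exact implicit form}
\begin{equation}\label{implicit}
u=2\rho\,F\Big(x+\rho^2y^2-\frac u{2\rho^2},\;2\rho^2y,\;\rho\Big),\qquad \rho=(1+4t)^{-1/2},
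\end{equation}
{\it where $F$ is smooth up to and including $t=T$} (Theorem 1).

\noindent
2) {\it $F$ and its companion for $v$ solve a real integral equation, whose only datum is the scattering map of $\hat L_1$ at $t=0$. The $n$-th iterate has error $O(\ep(1+t)^{-n})$ on $0\le t\le T$} (Theorems 2 and 3).

\noindent
3) {\it The same iterate gives $T$ with error $O(\ep^{2n-2})$.} In particular, one Abel integral of the scattering data gives $T$ up to a bounded error (Theorem 4).

For the system (\ref{ms}) we work in the regions $x+\rho^2y^2\ge-{\rm const}$, with an arbitrarily large constant. For dKP we also show that $T$ is the lifespan on the whole plane (Theorem 5).

\sect{2}
Choose $R>0$ such that the data are supported in $x+y^2<R$. As in \cite{MS08}, but with a shifted origin of time, we set
\[
X=x+\rho^2y^2,\qquad Y=2\rho^2y,\qquad u=2\rho V,\qquad v=2\rho B .
\]
Thus $t=0$ is $\rho=1$ and $t=\infty$ is $\rho=0$. We consider solutions that vanish for $X\ge R$. Since $\partial_x=\partial_X$ and $\partial_y=Y\partial_X+2\rho^2\partial_Y$, the system (\ref{ms}) becomes
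\begin{equation}\label{VB}
\begin{aligned}
V_{\rho X}&=2\rho V_{YY}+\rho^{-2}(VV_X)_X+2(B_XV_{XY}-B_YV_{XX}),\\
B_{\rho X}&=2\rho B_{YY}+\rho^{-2}VB_{XX}+2(B_XB_{XY}-B_YB_{XX}).
\end{aligned}
\end{equation}
The singularity at $\rho=0$ can be removed. As long as $V_X<\rho$, we replace $X$ by $\xi=X-V/\rho$ and define the {\it unfolded wave} $Z(\xi,Y,\rho)=(K,F)$ by
\begin{equation}\label{unf}
F=V,\qquad K_\xi=B_X-F_Y,\qquad K=0\ \hbox{ for }\xi\ge R .
\end{equation}
We put $\mu=\rho+F_\xi$. Then $X=\xi+F/\rho$ and $X_\xi=\mu/\rho$.

\stat{Lemma 1}{Formulas (\ref{unf}) give a one-to-one correspondence between the solutions of (\ref{VB}) with $V_X<\rho$ and the solutions, with $\mu>0$ and vanishing for $\xi\ge R$, of
\begin{equation}\label{P}
P[Z]Z=0,\qquad P[Z]=\partial_\xi\partial_\rho-2\mu\,\partial_Y^2-2(K_\xi-F_Y)\,\partial_\xi\partial_Y+2K_Y\,\partial_\xi^2 .
\end{equation}}

To prove it, we use
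\begin{equation}\label{chain}
\partial_X=\frac\rho\mu\partial_\xi,\qquad
\partial_Y|_X=\partial_Y-\frac{F_Y}\mu\partial_\xi,\qquad
\partial_\rho|_X-\frac V{\rho^2}\partial_X=\partial_\rho-\frac{F_\rho}\mu\partial_\xi .
\end{equation}
In particular $V_X=\rho-\rho^2/\mu$ and $V_Y=\rho F_Y/\mu$. Define $N,\Gamma$ by
\begin{equation}\label{NG}
B_X=N+F_Y,\qquad \rho B_Y=\tfrac12F_\rho+\mu\Gamma-NF_Y .
\end{equation}
Multiplied by $\mu^2/\rho^2$, the first equation (\ref{VB}) reads
\[
{\cal E}:=F_{\rho\xi}-2\mu F_{YY}-2(N-F_Y)F_{\xi Y}+2\Gamma F_{\xi\xi}=0 .
\]
The compatibility condition of (\ref{NG}) is $\mu(N_Y-\Gamma_\xi)={\cal E}/2$. Hence $N=K_\xi$ and $\Gamma=K_Y$, and ${\cal E}=0$ is the second component of (\ref{P}).

Using this compatibility, the second equation (\ref{VB}) becomes, in the variables $(\xi,Y,\rho)$,
\[
(\partial_\rho-2N\partial_Y+2\Gamma\partial_\xi)(N+F_Y)=\partial_Y(F_\rho+2\mu\Gamma-2NF_Y).
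\]
This simplifies to $N_\rho=2\mu\Gamma_Y+2(N-F_Y)N_Y-2\Gamma N_\xi$, the first component of (\ref{P}). Conversely, given $Z$, the relations (\ref{NG}) are compatible and define $B$, and the steps reverse. $\Box$

\vskip 5pt
We also need the linear wave. Let $\cD=\partial_X^{-1}\partial_Y^2$ be the Fourier multiplier $il^2/k$, and let
\[
V^\lin(\rho)=e^{-(1-\rho^2)\cD}V^0,\qquad V^0=\tfrac12u_0\big(X-\tfrac14Y^2,\tfrac12Y\big),\qquad G=V^\lin(0).
\]
For $s\ge0$, the symbol of $e^{-s\cD}$ is unimodular for real $k$, and is analytic and bounded for ${\rm Im}\,k>0$. So $e^{-s\cD}$ is unitary on every Sobolev space $H^j(\RR^2)$ and, by the Paley--Wiener theorem, it preserves support in $X\le R$. It follows that $V^\lin_\rho=-2\rho\int_X^\infty V^\lin_{YY}$, and that $V^\lin=G+O(\rho^2)$, with all $(X,Y)$-derivatives, on every half plane $X\ge{\rm const}$.

For functions vanishing when $\xi\ge R$, define the Abel operator
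\begin{equation}\label{abel}
\cA g(\xi,Y)=\int_\RR g(\xi+\theta^2,Y)\,d\theta,\qquad\hbox{so that}\quad \cA^2g_\xi=-\pi g .
\end{equation}
(The identity follows by using polar coordinates.) The integral $\int V^\lin(a+\theta^2,b+2\rho\theta,\rho)\,d\theta$ does not depend on $\rho$, because its $\partial_a\partial_\rho$ derivative is $\int\frac d{d\theta}V^\lin_Y\,d\theta=0$. Comparing $\rho=0$ with $\rho=1$ and using (\ref{abel}), we get
\[
G(\xi,Y)=-\frac1{2\pi}\int_{\RR^2}\partial_xu_0\big(\xi+\theta^2+\tfrac14Y^2-Yy,\,y\big)\,d\theta\,dy .
\]
Hence $m=-\min G_\xi$. This number is positive, since a nonzero function in $L^2$ cannot be monotone in $\xi$. As $G_\xi\to0$ at infinity, we may fix $A_0>0$ such that $G_\xi\ge-m/2$ for $\xi\le-A_0$.

\sect{3}
Fix $A\ge A_0+1$ and let
\[
\Omega(r)=\{r\le\rho\le1,\ \ \xi\ge-A-\rho,\ \ Y\in\RR\}.
\]
Write $\|\cdot\|_k$ for the norm of $H^k(\Omega(r))$, and $\cH(r)$ for the space of functions that lie in every $H^k(\Omega(r))$ and vanish for $\xi\ge R$. Constants and smallness thresholds may depend on $u_0,v_0,A$ and on the indices shown, but not on $\ep$ or $r$. The data (\ref{data}) determine $Z$ at $\rho=1$. There $Z=O(\ep)$ and $F=\ep V^0+O(\ep^2)$ in every Sobolev norm.

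\stat{Theorem 1}{For small $\ep$ there are a number $\rho_*=m\ep+O(\ep^2)$, independent of $A$, and a unique solution $Z\in\cH(\rho_*)$ of (\ref{P}) with these data. For all $k$,
\begin{equation}\label{bounds}
\|Z\|_k\le C_k\ep,\qquad \|F-\ep V^\lin\|_k\le C_k\ep^2 .
\end{equation}
The function $\mu$ is positive for $\rho>\rho_*$ and has a zero at $\rho=\rho_*$.

The corresponding solution of (\ref{ms}), (\ref{data}) is smooth for $0\le t<T=(\rho_*^{-2}-1)/4$, in a region containing $\{X\ge-A+C_*\}$, where $C_*$ does not depend on $A$. It satisfies $(T-t)\min u_x\to-1$ as $t\uparrow T$.}

The proof rests on an estimate that needs no positive lower bound for $\mu$. As in the work of Alinhac \cite{Al} and Christodoulou \cite{Chr}, the decrease of the Jacobian produces a term of good sign. Let $\varphi=-\rho-\xi$, let $\|\cdot\|_{(\Lambda)}$ be the $L^2$ norm on $\Omega(r)$ with weight $w=e^{-\Lambda\varphi}$, and let $\nabla$ be the gradient in all three variables.

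\stat{Lemma 2}{There are absolute constants $\delta,C$ with the following property. If $0\le r<1$, $Z,h\in\cH(r)$, $\|Z\|_{C^2}\le\delta$ and $\mu\ge0$, then for all $\Lambda\ge1$
\begin{equation}\label{energy}
\|\nabla h\|_{(\Lambda)}^2\le C\int_{\rho=1}w\,(h_\xi^2+h_Y^2)+\frac C\Lambda\,\|P[Z]h\|_{(\Lambda)}^2 .
\end{equation}}

Indeed, $-P=L\partial_\xi+2\mu\partial_Y^2$, where
\[
L=-\partial_\rho+\beta\partial_Y+\gamma\partial_\xi,\qquad \beta=2(K_\xi-F_Y),\qquad\gamma=-2K_Y .
\]
Put $e_1=\frac12h_\xi^2+\mu h_Y^2$ and $e_2=\frac12(Lh)^2+\mu h_Y^2$. Since $L\rho=-1$, we have
\[
-(Ph)(h_\xi-Lh)=Le_1-\partial_\xi e_2+\partial_Y\big(2\mu h_Y(h_\xi-Lh)\big)+h_Y^2+Q,
\]
\[
\begin{aligned}
Q={}&(\beta_\xi h_Y+\gamma_\xi h_\xi)Lh+2\mu h_Y(\beta_Yh_Y+\gamma_Yh_\xi)\\
&-2F_{\xi Y}h_Y(h_\xi-Lh)-h_Y^2\,(L-\partial_\xi)F_\xi .
\end{aligned}
\]
Thus $|Q|\le C\delta\,(h_\xi^2+h_Y^2+(Lh)^2)$. Multiply by $w$ and integrate over $\Omega(r)$. The outgoing flux is $we_1\ge0$ on $\rho=r$, and $w((1-\gamma)e_1+e_2)\ge0$ on the lateral boundary $\varphi=A$. For small $\delta$, the volume terms divided by $w$ are
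\[
\Lambda\big((1-\gamma)e_1+e_2\big)-e_1\,{\rm div}L+h_Y^2+Q\ \ge\ \tfrac14\Lambda\big(h_\xi^2+(Lh)^2\big)+\tfrac12h_Y^2 .
\]
The Cauchy--Schwarz inequality and $h_\rho=-Lh+\beta h_Y+\gamma h_\xi$ now give (\ref{energy}). $\Box$

\vskip 5pt
We prove Theorem 1 in four steps. We take $r\le1/2$, so that the Sobolev constants of $\Omega(r)$ are uniform.

\vskip 3pt\noindent
{\it (a) The linear problem.} Integration in $\xi$ from $\xi=R$ determines recursively, through (\ref{P}), all derivatives $\partial_\rho^jZ$ at $\rho=1$. They are $O(\ep)$ in every Sobolev norm. Call $Z\in\cH(r)$ {\it admissible} if it has this jet, $\inf\mu>0$, and $\|Z\|_7\le M\ep$, with $M$ to be fixed.

For admissible $Z$, the problem $P[Z]Z'=0$, with $Z'=Z$ at $\rho=1$, has a solution $Z'\in\cH(r)$ with the same jet. This follows by the usual reduction of a characteristic problem to a Cauchy problem \cite{Ren}. The operator is uniformly hyperbolic with time function $\varphi$, and we extend it to $\RR^3$ keeping this property, with $\beta=\gamma=0$ for $\xi\ge R$. The source $P[Z]Z$ is flat at $\rho=1$, so it extends by zero to $\rho\ge1$. We solve for $Z'-Z$ with zero data in the past. By finite propagation speed, $Z'-Z$ vanishes beyond the characteristic planes $\rho=1$ and $\xi=R$. The solution is unique by Lemma 2.

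\vskip 3pt\noindent
{\it (b) Estimates.} Apply Lemma 2 to $\partial^\alpha Z'$ for $|\alpha|\le k$, the derivatives being in all three variables. The source $P\partial^\alpha Z'$ consists of a constant multiple of a derivative of $Z'$ of order $|\alpha|+1$, which comes from the term $\rho$ in $\mu$, and of products
\[
\partial^iZ\,\partial^jZ',\qquad i,j\ge2,\quad i+j=|\alpha|+3 .
\]
The linear term is absorbed by taking $\Lambda$ large. Undifferentiated functions are controlled by their $\xi$-derivatives, since they vanish for $\xi\ge R$.

For $k=6$, one factor of each product has order at most $4$ and is bounded by the Sobolev inequality. Hence $\|Z'\|_7\le C_0\ep+C\|Z\|_7\|Z'\|_7$, with $C_0$ independent of $M$. If $M\ge4C_0$ and $\ep$ is small, then
\begin{equation}\label{low}
\|Z'\|_7\le M\ep/2 .
\end{equation}
For $k\ge7$, a factor of order $k+1$ is multiplied by a bounded second derivative. In the other products both orders are at most $k$, and the smaller is at most $k-2$. So, for large $\Lambda=\Lambda_k$ and the norm $[h]=\sum_{|\alpha|\le k}\|\nabla\partial^\alpha h\|_{(\Lambda)}$,
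\begin{equation}\label{high}
[Z']\le C_k\big(\ep+\|Z\|_k\|Z'\|_k\big)+\tfrac12[Z].
\end{equation}
No further smallness of $\ep$ is needed here.

Finally, two admissible functions satisfy $P[Z](Z'-\tilde Z')=(P[\tilde Z]-P[Z])\tilde Z'$. Therefore
\begin{equation}\label{contr}
\|\nabla(Z'-\tilde Z')\|_0\le C\ep\,\|\nabla(Z-\tilde Z)\|_0 .
\end{equation}
The same identity, with $\Lambda$ large, gives uniqueness. An admissible solution of (\ref{P}) coincides with any other solution in $\cH(r')$, $r\le r'<1$, with the same data, whether or not the latter is small.

\vskip 3pt\noindent
{\it (c) Continuation.} On $\Omega(1/2)$, the bound $\|Z\|_7\le M\ep$ implies $\mu\ge1/4$. Admissible functions exist by Borel's lemma, if $M$ is large. By (\ref{low})--(\ref{contr}), the iterates of $Z\mapsto Z'$ are admissible, are bounded in each $H^k$, and converge to a solution of (\ref{P}). By (\ref{high}) and induction on $k$, every admissible solution satisfies $\|Z\|_k\le C_k\ep$.

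Suppose an admissible solution exists on $\Omega(r)$, with $r>0$. By (\ref{low}), it has a smooth admissible extension to $\Omega(r')$ for some $r'<r$. All extensions with $\|Z\|_7\le M\ep$ have $|\mu_\rho|\le2$, so they have a common positive lower bound for $\mu$ if $r-r'$ is small. The map $Z\mapsto Z'$ preserves this set of extensions, by uniqueness on $\Omega(r)$. Iterating, we obtain an admissible solution on $\Omega(r')$.

Let $\rho_*$ be the infimum of the values of $r$ reached in this way. The uniform bounds give $Z\in\cH(\rho_*)$. Either $\rho_*=0$, or the infimum of $\mu$ on the slice $\rho=\rho_*$ is zero.

\vskip 3pt\noindent
{\it (d) Breaking.} The function $h=F-\ep V^\lin(\xi,Y,\rho)$ satisfies $P[0]h=O(\ep^2)$, and its jet at $\rho=1$ is $O(\ep^2)$, in every Sobolev norm. Lemma 2 with $Z=0$, used as in (b), gives the second bound (\ref{bounds}). Consequently
\[
\mu=\rho+\ep G_\xi+O(\ep\rho^2+\ep^2).
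\]
Since $\mu\ge0$, this excludes $\rho_*=0$. Then $\rho_*=-\inf F_\xi=m\ep+O(\ep^2)$, which proves (\ref{m}). The infimum is attained, and only in the compact set $\{G_\xi\le-3m/4\}$, which lies in $\xi>-A_0$. By uniqueness, $\rho_*$ is therefore independent of $A$.

Lemma 1 now gives $(u,v)$. We may take $C_*=2(1+\sup|V^\lin|)/m$, which bounds $|F|/\rho$. For $\rho$ near $\rho_*$, the minimum of $\mu$ over the slice is attained at interior points. There $F_{\xi\xi}=F_{\xi Y}=0$, so (\ref{P}) gives $\mu_\rho=1+2\mu F_{YY}$. Hence $\min\mu\sim\rho-\rho_*$. The blow-up rate follows from
\[
u_x=2\rho^2-2\rho^3/\mu,\qquad T-t\sim(\rho-\rho_*)/(2\rho_*^3).\qquad\Box
\]

By (\ref{chain}) and (\ref{NG}), the principal symbol of (\ref{ms}) is proportional to that of $P$. So our region is a domain of determinacy, and the standard local uniqueness theorem for hyperbolic systems applies. Every smooth solution of (\ref{ms}), (\ref{data}) that vanishes for $X\ge R$ agrees with ours in this region, and none stays smooth beyond $T$.

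\sect{4}
We turn to the direct problem. At fixed $t$, the characteristics of $\hat L_1$ are given by
\begin{equation}\label{char}
\frac{dx}{dy}=p+v_x,\qquad\frac{dp}{dy}=-u_x .
\end{equation}
In $X\ge R$ they are straight lines. We label such a line by
\begin{equation}\label{label}
z=\big(x-py-(t+\tfrac14)p^2,\ -p\big).
\end{equation}

\stat{Theorem 2}{Let $0\le t<T$. A characteristic which comes from $y=-\infty$ with a label $z_-$ whose first component is at least $-A+1$ stays in the region of Theorem 1. It leaves at $y=+\infty$ with a label $z_+$, and the map $z_-\mapsto z_+$ does not depend on $t$.}

In terms of $(x-py,p)$, this map is the inverse of the scattering vector of \cite{MS06}, and its constancy is the evolution law derived there formally.

To prove the theorem, we use $\theta=(p+Y)/(2\rho)$ as parameter along (\ref{char}). We have
\[
\frac{d\theta}{dy}=\frac{2\rho^2-u_x}{2\rho}=\frac{\rho^2}\mu>0,\qquad
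\frac{dY}{dy}=2\rho^2,\qquad \frac{dX}{dy}=2\rho(\theta+B_X).
\]
Since $\rho\,dX=\mu\,d\xi+F_Y\,dY$, it follows that $dY/d\theta=2\mu$ and $d\xi/d\theta=2\theta+2K_\xi$. The vector $z=(\xi-\theta^2,\,Y-2\rho\theta)$ coincides with (\ref{label}) for $\xi\ge R$, and it satisfies
\begin{equation}\label{flow}
\frac{dz}{d\theta}=2Z_\xi\big(z+(\theta^2,2\rho\theta),\rho\big).
\end{equation}
This equation is regular even at $\mu=0$ and at $\rho=0$. Its right side is $O(\ep)$ and vanishes for $\theta^2\ge R+A$. So $z=z_-+O(\ep)$ for all $\theta$, which gives the first assertions.

Let $f$ and $g$ denote $2Z_\xi$ and $2Z_Y$, evaluated as in (\ref{flow}) and regarded as functions of $(z,\theta,\rho)$. Direct differentiation gives
\begin{equation}\label{zc}
f_\rho-g_\theta+(g\cdot\nabla_z)f-(f\cdot\nabla_z)g=2P[Z]Z=0 .
\end{equation}
Fix $z_-$. By (\ref{zc}), the vector $e=\partial_\rho z-g(z,\theta,\rho)$ solves $de/d\theta=(e\cdot\nabla_z)f$. It vanishes for large negative $\theta$, hence everywhere. For large positive $\theta$ we have $g=0$, so $\partial_\rho z_+=0$. $\Box$

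\vskip 5pt
The map $z_-\mapsto\frac12(z_++z_-)$ is $C^1$-close to the identity. We define the {\it scattering datum} $\Delta=(\Delta_1,\Delta_2)$ as the deflection, viewed as a function of the midpoint:
\begin{equation}\label{Delta}
\Delta\big(\tfrac12(z_++z_-)\big)=z_+-z_- .
\end{equation}
It is computed from $\ep u_0,\ep v_0$ by solving the ordinary differential equations (\ref{char}) at $t=0$. On each half plane $\Pi_A=\{\xi\ge-A\}$, it is compactly supported, depends smoothly on small $\ep$, and vanishes at $\ep=0$.

\sect{5}
To invert (\ref{Delta}), consider any $C^2$-small function $Z(\xi,Y)$ that vanishes for $\xi\ge R$, and any $|\rho|\le1$. The solution of (\ref{flow}) with midpoint $\zeta$ is the fixed point of the contraction
\begin{equation}\label{mid}
z(\theta)=\zeta+\int_\RR{\rm sgn}(\theta-\theta')\,Z_\xi\big(z(\theta')+(\theta'^2,2\rho\theta')\big)\,d\theta' .
\end{equation}
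Define
\[
\Delta_\rho[Z](\zeta)=2\int_\RR Z_\xi\big(z(\theta)+(\theta^2,2\rho\theta)\big)\,d\theta,\qquad
\cN_\rho[Z]=\Delta_\rho[Z]-2\cA Z_\xi .
\]
Write $|\cdot|_{k,A}$ for the $C^k$ norm on $\Pi_A$.

\stat{Theorem 3}{For $\rho_*\le\rho\le1$, the unfolded wave satisfies
\begin{equation}\label{inv}
Z=-\frac1{2\pi}\,\cA\big(\Delta-\cN_\rho[Z]\big).
\end{equation}
Let $Z^{(0)}=0$ and $Z^{(n+1)}=-\frac1{2\pi}\cA(\Delta-\cN_\rho[Z^{(n)}])$. Then, for all $n,k$ and small $\ep$,
\begin{equation}\label{err}
|Z-Z^{(n)}|_{k,A}\le C_{n,k}\,\ep\,(1+4t)^{-n},\qquad0\le t\le T .
\end{equation}}

Time enters (\ref{inv}) only as a parameter. The fields $u,v$ are recovered from $Z$ by (\ref{implicit}) and (\ref{NG}). The first iterate $Z^{(1)}=-\cA\Delta/2\pi$ is independent of time, and
\[
F^{(1)}(\xi,Y)=\frac1{2\pi}\int_\RR(p_+-p_-)(\xi+\theta^2,Y)\,d\theta
\]
is the Abel integral of the momentum transfer.

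Equation (\ref{inv}) follows by applying $\cA$ to the identity $\Delta_\rho[Z]=\Delta$ of Theorem 2 and using (\ref{abel}). It holds at $\rho_*$ by continuity. For (\ref{err}) we claim that
\begin{equation}\label{lip}
|\cN_\rho[Z]-\cN_\rho[\tilde Z]|_{k,A}\le C\,(\rho^2+\ep^2)\,|Z-\tilde Z|_{k+4,A+1}
\end{equation}
whenever $|Z|_{k+4,A+1}$ and $|\tilde Z|_{k+4,A+1}$ are $O(\ep)$.

Take $U,H$ of norm at most $1$ in $C^{k+4}(\Pi_{A+1})$, vanishing for $\xi\ge R$, and put
\[
\Psi(\zeta;\rho,s,\lambda)=\Delta_\rho[sU+\lambda H](\zeta).
\]
By the implicit function theorem applied to (\ref{mid}), $\Psi$ has uniformly bounded derivatives up to order $k+3$ for $\zeta\in\Pi_A$, $|\rho|\le1$ and small $s,\lambda$. If $z(\theta)$ solves (\ref{mid}) for $(Z,\rho)$, then $z(-\theta)$ solves it for $(-Z,-\rho)$. Therefore
\[
\Psi(\zeta;-\rho,-s,-\lambda)=-\Psi(\zeta;\rho,s,\lambda).
\]
So $\Psi_\lambda(\zeta;\rho,s,0)$ is even in $(\rho,s)$. At $\rho=s=0$ it equals $2\cA H_\xi$, and Taylor's formula gives
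\[
|\Psi_\lambda(\,\cdot\,;\rho,s,0)-2\cA H_\xi|_{k,A}\le C(\rho^2+s^2).
\]
This bounds the differential of $\cN_\rho$. Integration along the segment from $\tilde Z$ to $Z$ gives (\ref{lip}).

The operator $\cA$ is bounded in each norm $|\cdot|_{k,A}$, and $\cN_\rho[0]=0$. By induction, all iterates are $O(\ep)$ in each such norm. We use Theorems 1 and 2 with $A+n+2$ in place of $A$, and apply (\ref{lip}) $n$ times:
\[
|Z-Z^{(n)}|_{k,A}\le C(\rho^2+\ep^2)^n\,|Z|_{k+4n,A+n}.
\]
Since $\rho\ge\rho_*\ge m\ep/2$ and $\rho^2=(1+4t)^{-1}$, this is (\ref{err}). $\Box$

\sect{6}
The iterates $Z^{(n)}=(K^{(n)},F^{(n)})$ are defined for all $\rho\in[0,1]$. They can thus be used to locate the breaking time without knowing it in advance.

\stat{Theorem 4}{For $n\ge1$ and small $\ep$, the equation
\begin{equation}\label{root}
\rho+\min_{\Pi_A}\partial_\xi F^{(n)}(\,\cdot\,,\rho)=0
\end{equation}
has exactly one root $\rho_n\in[0,1]$, and
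\begin{equation}\label{Tn}
T=\tfrac14(\rho_n^{-2}-1)+O(\ep^{2n-2}).
\end{equation}
In particular,
\begin{equation}\label{T1}
T=\pi^2\Big(\max_{\Pi_A}\,\cA\,\partial_\xi\Delta_2\Big)^{-2}+O(1).
\end{equation}
If, moreover, $G_\xi$ has a unique minimum point and it is nondegenerate, then $T$ has a complete asymptotic expansion $T\sim\ep^{-2}\sum_{j\ge0}c_j\ep^j$, free of logarithms. In this case $u(\cdot,\cdot,T)$ has a single singular point $(x_*,y_*)$, and $u-u_*\sim-c\,(x-x_*)^{1/3}$ along $y=y_*$, with $c>0$.}

To see this, observe that $Z^{(n)}$ is smooth in $(\xi,Y,\rho,\ep)$, has compact support in $\Pi_A$, and vanishes at $\ep=0$. Hence $\partial_\rho\partial_\xi F^{(n)}=O(\ep)$, and the left side of (\ref{root}) increases with slope at least $1/2$. It is nonpositive at $\rho=0$ and positive at $\rho=1$. At $\rho=\rho_*$ it is $O(\ep^{2n+1})$, by (\ref{err}) and Theorem 1. So $\rho_n-\rho_*=O(\ep^{2n+1})$. As $\rho_*\sim m\ep$, this gives (\ref{Tn}), and (\ref{T1}) is the case $n=1$.

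The function $F^{(n)}/\ep$ is smooth. It equals $G$ at $\ep=\rho=0$, by (\ref{bounds}), (\ref{err}) and (\ref{lip}). Put $\rho=\ep\lambda$ and consider the system
\[
\lambda+\partial_\xi F^{(n)}/\ep=0,\qquad \partial_\xi^2F^{(n)}/\ep=0,\qquad\partial_\xi\partial_YF^{(n)}/\ep=0
\]
for $(\xi,Y,\lambda)$. In the nondegenerate case, its Jacobian is invertible at $\ep=0$, $\lambda=m$ and the minimum point of $G_\xi$. The solution is smooth in $\ep$ and gives the global minimum in (\ref{root}). So $\rho_n/\ep$ is smooth in $\ep$, and (\ref{Tn}) yields the expansion.

In the same case, $\mu(\cdot,\rho_*)$ has a single zero, a nondegenerate minimum. There $X_\xi=X_{\xi\xi}=0$, $X_{\xi\xi\xi}>0$ and $u_\xi=-2\rho_*^2$, which gives the cube root. $\Box$

\sect{7}
In the dKP reduction, no singularity forms earlier outside the region of Theorem 1.

\stat{Theorem 5}{Let $v_0=0$ and let $\ep$ be small. Then $v=0$, and $u$ extends to a smooth solution of (\ref{dkp}) on $\RR^2\times[0,T)$. It vanishes for $X\ge R$, and $V$ is continuous in time with values in every $H^k(\RR^2)$. The solution is unique in this class, and $T$ is its lifespan.}

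With $\sigma=1/\rho$, the equation is
\begin{equation}\label{hopf}
V_\sigma+VV_X+2\rho^3\,\cD V=0 .
\end{equation}
Since $\cD$ is a skew-adjoint Fourier multiplier, the standard energy method \cite{Kato} applies. It gives a maximal solution of the Duhamel form of (\ref{hopf}), continuous in every $H^k$. This solution persists as long as $V_X,V_Y$ are bounded, and $\frac d{d\sigma}\|V\|_{H^k}\le C_k\|V\|_{H^k}^2$ for $k\ge3$.

The propagator is unitary and preserves support in $X\le R$, so it does not increase the $L^2$ norm over $X>R$. Duhamel's formula and Gronwall's lemma then give $V=0$ there. Consequently $\cD V=\Phi_{YY}$, where $\Phi=-\int_X^\infty V$. For any derivative $\partial^\alpha$ in $(X,Y)$,
\begin{equation}\label{flux}
-2\int\partial^\alpha V\,\partial^\alpha\Phi_{YY}\,dY=\partial_X\int(\partial^\alpha\Phi_Y)^2\,dY .
\end{equation}
Thus, in an energy estimate on a strip, this term has a favourable sign at the left edge. We always let that edge tend to $-\infty$. Applied to the difference of two solutions, this proves uniqueness.

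As long as $\sup V_X<\rho$ and $\rho>\rho_*$, the unfolding of $(V,0)$ coincides with $Z$, by step (b) of \S3. In particular $K=-\Phi_Y$. It remains to control $V$ far to the left.

Let $\kappa>0$ be small, depending only on $u_0$. For $\sigma\le\sigma_1=\kappa/\ep$, the energy inequality and Duhamel's formula give
\[
\|V\|_{H^4}\le C\ep,\qquad \|V-\ep V^\lin\|_{H^3}\le C\kappa\ep,\qquad |V_X|\le\rho/2 .
\]
Choose $X_0$ such that $\|G\|_{H^3(X<X_0)}\le\kappa$, and then $A$ such that $-A+C_*\le X_0-2/m$. Put
\[
X_b=X_0-\ep\sigma,\qquad E(\sigma)=\|V\|_{H^3(X<X_b)} .
\]
Since $V^\lin(\rho)\to G$ in $H^3$ as $\rho\to0$, we have $E(\sigma_1)\le C_1\kappa\ep$ for small $\ep$, with $C_1$ independent of $\kappa$ and $A$. For $\sigma\le1/\rho_*\le2/(m\ep)$, the half plane $X\ge X_b$ lies in the region of Theorem 1.

Suppose that $V$ exists on $[\sigma_1,\sigma_2)$, where $\sigma_2\le1/\rho_*$, with $\sup V_X<\rho$ and $E\le2C_1\kappa\ep$. For small $\kappa$, the Sobolev inequality gives
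\[
|V|\le\ep,\qquad|V_X|+|V_Y|\le\rho/2\qquad\hbox{for }X\le X_b .
\]
On the line $X=X_b$ we then have $\rho/\mu\in[1/2,3/2]$. Also, $F/\rho$ is bounded with all its $(\xi,Y)$-derivatives. So (\ref{chain}), (\ref{bounds}) and $\Phi_Y=-K$ give
\[
\int(\partial^\alpha\Phi_Y)^2(X_b,Y)\,dY\le C_A\ep^2,\qquad|\alpha|\le3 .
\]
The motion of the boundary and the transport term together contribute $-\int(\ep+V)(\partial^\alpha V)^2\,dY\le0$ to $dE^2/d\sigma$. The remaining nonlinear terms are $O(E^3)$, by the embeddings $H^3\subset W^{1,\infty}$ and $H^1\subset L^4$ on a half plane. With (\ref{flux}) we obtain
\[
\frac{dE^2}{d\sigma}\le CE^3+C_A\,\rho^3\ep^2,
\]
where $C$ is an absolute constant. Integration gives
\[
E^2\le C_1^2\kappa^2\ep^2+\frac{16\,C}m\,C_1^3\kappa^3\ep^2+\frac{C_A}{2\kappa^2}\,\ep^4\le2C_1^2\kappa^2\ep^2,
\]
if first $\kappa$ and then $\ep$ are small enough.

For $X\ge X_b$ we have $V_X=\rho-\rho^2/\mu\le\rho-\rho^2/2$. Both assumptions are thus improved. Moreover, $V_X$ and $V_Y=\rho F_Y/\mu$ are bounded there as long as $\rho$ stays away from $\rho_*$. By continuity, $V$ exists for all $\rho>\rho_*$. By Theorem 1, its gradient blows up at $\rho_*$. $\Box$

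\vskip 8pt\noindent
{\it Remark 1}. The bounds (\ref{bounds}) prove the longtime formula of \cite{MS08} for small data, with $F=\ep G+O(\ep^2+\ep/t)$. Theorem 3 refines it to all orders. It is asymptotic in nature: each iteration loses derivatives, and we do not claim that the sequence $Z^{(n)}$ converges. We make no statement about large data, about $t>T$, or about the existence of the analytic eigenfunctions.

\vskip 3pt\noindent
{\it Remark 2}. The variable $x-2tu$ comes from \cite{MS08}. The variable $x-tu$ was used in \cite{GKE}, where the smoothness of the unfolded function at breaking was observed numerically. Theorem 1 proves this kind of regularity for small data. Equation (\ref{P}) has the structure of the second heavenly equation, which is related to dKP by a reduction and a Legendre transform \cite{DMT}. Its coefficients depend only on first derivatives of $Z$. This is why the Nash--Moser scheme and the nondegeneracy condition of \cite{Al} are not needed.

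\vskip 3pt\noindent
{\it Remark 3}. For $v=0$, equations (\ref{char}) are Newton's equations in the potential $u$, and $d^2X/dy^2=2\rho^3/\mu$. So the function $X$ is strictly convex along the trajectories of Theorem 2 up to breaking. This is the analogue of the condition under which Herglotz \cite{Her} solved the radial travel time problem by Abel inversion, and (\ref{inv}) is a perturbation of that method.

\begin{thebibliography}{99}
\bibitem{MS06} S. V. Manakov and P. M. Santini, The Cauchy problem on the plane for the dispersionless Kadomtsev--Petviashvili equation, JETP Lett. {\bf 83} (2006) 462--466.
\bibitem{MS08} S. V. Manakov and P. M. Santini, On the solutions of the dKP equation: nonlinear Riemann Hilbert problem, longtime behaviour, implicit solutions and wave breaking, J. Phys. A {\bf 41} (2008) 055204.
\bibitem{MS11} S. V. Manakov and P. M. Santini, On the dispersionless Kadomtsev--Petviashvili equation in $n+1$ dimensions: exact solutions, the Cauchy problem for small initial data and wave breaking, arXiv:1001.2134.
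\bibitem{GSW} P. G. Grinevich, P. M. Santini and D. Wu, The Cauchy problem for the Pavlov equation, arXiv:1310.5834.
\bibitem{Wu} D. Wu, The Cauchy problem for the Pavlov equation with large data, arXiv:1501.05780.
\bibitem{GS} P. G. Grinevich and P. M. Santini, Holomorphic eigenfunctions of the vector field associated with the dispersionless Kadomtsev--Petviashvili equation, arXiv:1111.4446.
\bibitem{Roz} A. Rozanova, The Khokhlov--Zabolotskaya--Kuznetsov equation, C. R. Math. Acad. Sci. Paris {\bf 344} (2007) 337--342.
\bibitem{GKE} T. Grava, C. Klein and J. Eggers, Shock formation in the dispersionless Kadomtsev--Petviashvili equation, arXiv:1505.06453.
\bibitem{Al} S. Alinhac, Blowup of small data solutions for a quasilinear wave equation in two space dimensions, Ann. of Math. {\bf 149} (1999) 97--127.
\bibitem{DWY} B. Ding, I. Witt and H. Yin, Blowup of smooth solutions for general 2-D quasilinear wave equations with small initial data, arXiv:1307.1978.
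\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang and P. Yu, Inevitable shock formation for 3-D compressible Euler flows, arXiv:2608.09843.
\bibitem{Chr} D. Christodoulou, {\it The Formation of Shocks in 3-Dimensional Fluids}, European Mathematical Society, 2007.
\bibitem{Ren} A. D. Rendall, Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations, Proc. Roy. Soc. London A {\bf 427} (1990) 221--239.
\bibitem{Kato} T. Kato, Quasi-linear equations of evolution, with applications to partial differential equations, Lecture Notes in Math. {\bf 448}, Springer, 1975, 25--70.
\bibitem{DMT} M. Dunajski, L. J. Mason and K. P. Tod, Einstein--Weyl geometry, the dKP equation and twistor theory, J. Geom. Phys. {\bf 37} (2001) 63--93.
\bibitem{Her} G. Herglotz, \"Uber das Benndorfsche Problem der Fortpflanzungsgeschwindigkeit der Erdbebenstrahlen, Phys. Z. {\bf 8} (1907) 145--147.
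\end{thebibliography}

\end{document}
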